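\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sh}{\mathsf{h}}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[NLKG below the mass-critical power]{Scattering in the energy space below the mass-critical power for the one-dimensional NLKG equation}
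\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Klein-Gordon equation on the line with nonlinearity $|u|^p$, $3<p\le5$. In this whole range we prove scattering in the energy space, with no spatial decay of the data, both for small solutions and for even solutions that stay near the soliton. For $p$ in an interval $(p_*,5]$ we then classify all even solutions with energy at most slightly above that of the soliton. Strichartz estimates cannot give such results when $p<5$. They are replaced by a cancellation on plane waves, which is made quantitative by bilinear estimates and does not require the nonlinearity to be a polynomial.
\end{abstract}

\maketitle

\section{Introduction}

We consider real solutions of the nonlinear Klein-Gordon equation
\begin{equation}\label{eq:NLKG}
u_{tt}-u_{xx}+u=|u|^p,\qquad (t,x)\in\R^{1+1},\quad 3<p\le5 .
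\end{equation}
The Cauchy problem is locally wellposed for $\vec u=(u,\dot u)$ in $\HH=H^1\times L^2$, and it conserves
\[
E(\vec u)=\int\Big[\frac12(\dot u^2+u_x^2+u^2)-\frac{|u|^pu}{p+1}\Big]dx .
\]
The nonzero static solutions in $H^1$ are the translates of the soliton
\[
Q(x)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\cosh^{-\frac2{p-1}}\Big(\frac{p-1}2x\Big),
\]
and we write $E(Q)$ for $E(Q,0)$. We say that $u$ \emph{scatters to $0$}, or \emph{to $Q$}, if $\vec u(t)$, respectively $\vec u(t)-(Q,0)$, approaches a free Klein-Gordon solution in $\HH$ as $t\to\I$. Our main results are the following.

\begin{thm}\label{thm:scat}
Let $3<p\le 5$.
\begin{enumerate}
\item[(i)] All sufficiently small data in $\HH$ lead to global solutions of \eqref{eq:NLKG} which scatter to $0$. More generally, a solution which is bounded in $\HH$ on $[0,\I)$ scatters to $0$ if and only if $\|u(t)\|_{L^\I}\to0$.
\item[(ii)] There is $\nu>0$ such that every even solution with $\|\vec u(t)-(Q,0)\|_\HH\le\nu$ for all $t\ge0$ scatters to $Q$.
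\end{enumerate}
\end{thm}

\begin{thm}\label{thm:main}
There is $p_*<5$ with the following property. For each $p\in(p_*,5]$ there is $\e>0$ such that every even solution of \eqref{eq:NLKG} with $E(\vec u)<E(Q)+\e^2$ does exactly one of the following in forward time:
\begin{itemize}
\item it blows up in finite time,
\item it is global and scatters to $0$,
\item it is global and scatters to $Q$.
\end{itemize}
The same holds in backward time, and all nine combinations occur.
\end{thm}

For the remaining powers, only one thing can prevent scattering below the soliton.

\begin{cor}\label{cor:compact}
Let $3<p\le5$ and consider the solutions, even or not, with $E(\vec u)<E(Q)$ and $\|u(0)\|_{H^1}<\|Q\|_{H^1}$. Either all of them scatter to $0$, or one of them is nonzero and has a trajectory which is precompact in $\HH$ up to translations.
\end{cor}

Krieger, Nakanishi and Schlag \cite{KNS} proved the analogue of Theorem~\ref{thm:main} for the nonlinearity $|u|^{p-1}u$ with $p>5$. They suggested that the right range is $p>3$, and identified small data scattering below the mass-critical power $p=5$ as the main obstruction. Equation \eqref{eq:NLKG} has the same soliton and the same linearized operator as theirs, and for this equation Theorem~\ref{thm:scat} removes the obstruction for every $p>3$.

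The difficulty is visible on a free wave packet of width $L\gg1$ and amplitude $L^{-1/2}$. It has energy of order one and stays coherent for a time $L^2$. For $|u|^{p-1}u$ the first Duhamel iterate then has size $L^{(5-p)/2}$, so for $p<5$ no perturbative argument can rely on the size of the nonlinearity alone. On the other hand, $|\cos t|^p$ contains only even harmonics, which are not resonant. Heuristically, a resonant term appears only in the second iterate, with size $L^{3-p}$. This suggests that $p=3$ is the natural limit.

Two limitations should be stated. Evenness of the nonlinearity is essential to the proof, and the question of \cite{KNS} for $|u|^{p-1}u$ with $3<p<5$ is not decided here. Also, $p_*$ comes from a compactness argument and is not explicit.

Small data scattering for $p>3$ is known in weighted spaces, see \cite{HN}. For $p=4$ and localized data, the dynamics near $Q$ was described by Kairzhan and Pusateri \cite{KP}; a quartic model with an internal mode is treated in \cite{CDKP}. For even data in the energy space and the nonlinearity $|u|^{p-1}u$, $p>3$, Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that solutions staying near $Q$ converge to it on compact sets. Scattering without weights below the mass-critical power was obtained for quadratic nonlinearities in higher dimensions by Schottdorf \cite{Sch}, using the spaces $U^2$ and $V^2$, and for radial data by Guo and Shen \cite{GS}, using normal forms in the sense of Shatah \cite{Sh}. These arguments use the multilinear structure of the nonlinearity, which \eqref{eq:NLKG} has only for $p=4$. The expansion of a nonpolynomial nonlinearity into harmonics was used for localized waves by Masaki and Segata \cite{MS}. Bilinear $L^2$ estimates of the kind needed here appear in Ozawa and Tsutsumi \cite{OT}, and they are central in the work of Ifrim and Tataru \cite{IT} on nonlocalized solutions in one dimension.

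The new ingredient is Lemma~\ref{lem:cancel}, which leads to the nonlinear estimate of Proposition~\ref{prop:nonlin}. Section~\ref{sec:global} contains the global arguments. They follow Payne and Sattinger \cite{PS}, Kenig and Merle \cite{KM} (see also \cite{IMN,KSV}), and the one-pass method of \cite{NS,KNS}. Sections~\ref{sec:zero} and~\ref{sec:soliton} contain the perturbation theory near $0$ and near $Q$.

\section{Scattering, trapping, and blowup}\label{sec:global}

Let $\om=(1-\p_x^2)^{1/2}$. To a solution $u$ we associate $\psi=u-i\om^{-1}\dot u$, so that
\begin{equation}\label{eq:psi}
u=\Re\psi,\qquad \|\psi\|_{H^1}=\|\vec u\|_\HH,\qquad \dot\psi=i\om\psi-i\om^{-1}|u|^p .
\end{equation}
Set $S(u;I)=\|\psi\|_{L^8(I\times\R)}$. Free waves satisfy $\|e^{it\om}h\|_{L^s(\R^2)}\lec\|h\|_{H^1}$ for $6\le s\le\I$. The only other dispersive input of this section is the following statement, which is proved in Section~\ref{sec:zero}.

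\begin{prop}\label{prop:pert}
Let $u,\tilde u$ solve \eqref{eq:NLKG} on an interval $I\ni t_0$, and let both be bounded in $\HH$ by $B\ge1$. The following hold uniformly for $p$ in compact subsets of $(3,5]$.
\begin{enumerate}
\item[(a)] There is $\eta_0(B)>0$ such that $\|\psi\|_{L^\I(I\times\R)}\le\eta_0$ implies $S(u;I)\lec B$.
\item[(b)] If $I=[t_0,\I)$ and $S(u;I)<\I$, then $u$ scatters to $0$.
\item[(c)] For every $\de>0$ there is $\eta(B,\de)>0$ such that
\[
S(\tilde u;I)\le B,\qquad \|e^{i(t-t_0)\om}(\psi-\tilde\psi)(t_0)\|_{L^8(I\times\R)}\le\eta
\]
imply $\|\psi-\tilde\psi\|_{L^8(I\times\R)}\le\de$.
\end{enumerate}
\end{prop}

\subsection{Variational and hyperbolic estimates}

Define
\[
r=\frac{\|u\|_{H^1}}{\|Q\|_{H^1}},\qquad d=\|\vec u-(Q,0)\|_\HH,\qquad K_2(u)=\int u_x^2-\frac{p-1}{2(p+1)}|u|^pu\,dx .
\]
The optimizers of the embedding $H^1\subset L^{p+1}$ are the multiples of translates of $Q$, and normalized optimizing sequences are precompact up to translations \cite{Li}. In particular,
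\begin{equation}\label{eq:well}
E(\vec u)\ge\frac12\|\dot u\|_2^2+\|Q\|_{H^1}^2\Big(\frac{r^2}2-\frac{r^{p+1}}{p+1}\Big),
\end{equation}
and the last term takes its maximum $E(Q)$ at $r=1$. Hence $E\simeq\|\vec u\|_\HH^2$ for $r\le 11/10$. If $E\le E(Q)$ and $r=1$, then $\vec u$ is a translate of $(Q,0)$. Therefore the set $\{E\le E(Q),\ r\le1\}$ is invariant and consists of global bounded solutions.

Until the end of Section~\ref{sec:blow} we assume that $4\le p\le5$, that $u$ is even, and that $E(\vec u)\le E(Q)+\e^2$.

\begin{lem}\label{lem:var}
\textup{(a)} For each $\de>0$ there is $c(\de)>0$ such that $d\ge\de$ implies $|r-1|\ge c(\de)$, provided $5-p+\e$ is small depending on $\de$.

\textup{(b)} Let $M$ be the value of $\|Q\|_2^2$ for $p=5$. If $r\le1$, then
\begin{equation}\label{eq:K2}
K_2(u)\ge M^{-1}\|\dot u\|_2^2\|u_x\|_2^2-o(1),
\end{equation}
where $o(1)\to0$ as $5-p+\e\to0$. This part does not use evenness, and the error vanishes if $p=5$ and $\e=0$.
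\end{lem}

\begin{proof}
On bounded sets of $\HH$, replacing $p$ by $5$ changes $E$, $r$, $d$ and $K_2$ by $o(1)$. If (a) failed, we would get a sequence with $r\to1$ and $E\le E(Q)+o(1)$. Then $\dot u\to0$, the sequence is optimizing, and $\int|u|^5u\to\int Q^6$. Being even, it converges to $(Q,0)$, a contradiction.

For $p=5$ one has $2E(\vec u)=\|\dot u\|_2^2+\|u\|_2^2+K_2(u)$, $2E(Q)=M$ and $\|Q\|_{H^1}^2=\frac32M$. Put $\mu=\|u\|_2^2/M$. The energy bound and the sharp Gagliardo-Nirenberg inequality \cite{W} give
\[
\|\dot u\|_2^2+K_2\le(1-\mu)M+o(1),\qquad K_2\ge(1-\mu^2)\|u_x\|_2^2-o(1).
\]
Also $\|u_x\|_2^2\le(\frac32-\mu)M+o(1)$, since $r\le1$. If $\mu>1$, these three inequalities yield $(\mu-1)^2(\mu+\frac12)\le o(1)$. So $\mu\le1+o(1)$ in all cases, and $K_2\ge-o(1)$. It follows that $1-\mu^2\ge\|\dot u\|_2^2/M-o(1)$, which proves \eqref{eq:K2}.
\end{proof}

For $p>3$ the operator $L_+=-\p_x^2+1-pQ^{p-1}$ has exactly two eigenvalues and no threshold resonance, see \cite[Lemma 9.1]{KS} and \cite[Section 3]{KNS}. The eigenvalues are $-k^2$, with an even eigenfunction $\rho>0$ normalized in $L^2$, and $0$, with the odd eigenfunction $Q'$. Write
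\[
u=Q+v,\qquad v=\la\rho+w,\qquad w\perp\rho .
\]

\begin{lem}\label{lem:hyp}
For a small constant $\de_0>0$ the following hold.
\begin{enumerate}
\item[(a)] If $d\le\de_0$, then $d\lec|\la|+\e$ and $\ddot\la=k^2\la+O(d^2)$.
\item[(b)] If $\e\ll R<\de_0$, a time interval on which $R\le d\le\de_0$ has length $O(|\log R|)$. If $d\le\de_0$ for all large $t$, then $\limsup_{t\to\I}d\lec\e$.
\item[(c)] If $d=\de_0$ and $\e\le\de_0^2$, then $r-1$ has the sign of $\la$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\LR{L_+w,w}\simeq\|w\|_{H^1}^2$ and
\begin{equation}\label{eq:expand}
2E(\vec u)-2E(Q)=\|\dot v\|_2^2+\LR{L_+w,w}-k^2\la^2+O(d^3).
\end{equation}
This and the equation give (a). Consequently $\p_t^2|\la|\ge\frac12k^2|\la|$ whenever $|\la|\ge\e$ and $d\le\de_0$, which gives (b).

For (c), write $Q=\la_Q\rho+w_Q$ in the same way. Then $\la_Q>0$. Since $L_+Q=-(p-1)Q^p$, we have $\LR{L_+w_Q,w_Q}<k^2\la_Q^2$. By \eqref{eq:expand}, $|\la|\simeq\de_0$ and $\LR{L_+w,w}\le k^2\la^2+O(\de_0^3)$. By Cauchy-Schwarz,
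\[
(p-1)\LR{Q,v}_{H^1}=-\LR{L_+Q,v}=k^2\la_Q\la-\LR{L_+w_Q,w}
\]
has the sign of $\la$ and size $\simeq\de_0$. It therefore determines the sign of $\|Q+v\|_{H^1}^2-\|Q\|_{H^1}^2$.
\end{proof}

\subsection{The one-pass theorem}

We use two virial identities. First, $y=\|u\|_2^2$ satisfies
\begin{equation}\label{eq:y}
\ddot y=(p+3)\|\dot u\|_2^2+(p-1)\|Q\|_{H^1}^2(r^2-1)-2(p+1)\big(E(\vec u)-E(Q)\big).
\end{equation}
Second, let $\chi_0\in C_c^\I(-2,2)$ equal $1$ on $[-1,1]$, and let $\ell(t)\ge1$ with $|\dot\ell|\le1$. For bounded solutions, $\mathcal V=\int\chi_0(x/\ell)\,\dot u\,(xu_x+\frac12u)\,dx$ satisfies
\begin{equation}\label{eq:vir}
\dot{\mathcal V}=-K_2(u)+O\big(\|\vec u\|_{\HH(|x|\ge\ell)}^2\big).
\end{equation}

\begin{thm}\label{thm:onepass}
There is $R\in(0,\de_0/4)$ such that, if $5-p+\e$ is small, there are no times $T_1<t_0<T_2$ with $d(T_1)\le R$, $d(t_0)\ge\de_0$ and $d(T_2)\le R$.
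\end{thm}

\begin{proof}
We will choose $R$ first and $5-p+\e$ afterwards. Suppose such times exist. We may assume that $d=R$ at $T_1$ and $T_2$, and $d\ge R$ in between. By Lemma~\ref{lem:var}(a), the sign of $r-1$ is constant on $[T_1,T_2]$. Since $|\dot d|\lec d$ while $d\le1$, there is an absolute $\tau>0$ such that $d\ge\de_0/2$ within time $\tau$ of any point where $d\ge\de_0$.

If $r>1$, then \eqref{eq:y} gives $\ddot y\ge0$ on $[T_1,T_2]$ and $\ddot y\gtrsim c(\de_0/2)$ for $|t-t_0|\le\tau$. For small $R$ this contradicts $|\dot y(T_i)|\lec R$.

Now let $r<1$. We claim that there is $c_1>0$, independent of $R$, such that
\begin{equation}\label{eq:claim}
\int_{t_1-\tau}^{t_1+\tau}K_2(u)\,dt\ge c_1\quad\text{whenever } t_1\in[T_1,T_2],\ d(t_1)\ge\de_0 .
\end{equation}
Otherwise there is a sequence $u_n$ of such solutions, with $t_1=0$, $p_n\to5$ and $\e_n\to0$, for which the integral is at most $o(1)$. Any weak limit $U$ of spatial translates of $u_n$ solves the equation with $p=5$ on $[-\tau,\tau]$. By \eqref{eq:K2} it satisfies $\|\dot U\|_2\|U_x\|_2\equiv0$, so it is static. It is not a translate of $Q$, because $r(u_n(0))\le1-c(\de_0)$. Hence $U=0$, and $u_n\to0$ uniformly on $[-\tau,\tau]\times\R$.

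On this time interval we therefore have $K_2(u_n)=\|\p_xu_n\|_2^2+o(1)$ and $\psi_n=e^{it\om}\psi_n(0)+o(1)$ in $H^1$. By Plancherel,
\[
\|\p_x\psi_n(0)\|_2^2\lec_\tau\int_{-\tau}^\tau\|\p_x\Re e^{it\om}\psi_n(0)\|_2^2\,dt\to0 .
\]
Thus $e^{it\om}\psi_n(0)$ tends to zero in $L^\I(\R^2)$, and so in $L^8(\R^2)$. Proposition~\ref{prop:pert}(c) with $\tilde u=0$ gives $S(u_n;[0,T_2])\to0$. This is impossible, since $T_2\ge\tau$ and $\vec u_n(T_2)$ is close to $(Q,0)$. The claim follows.

Let $T=T_2-T_1$. By Lemma~\ref{lem:hyp}(b), the number of disjoint intervals as in \eqref{eq:claim} can be taken $\gtrsim1+T/|\log R|$. Elsewhere $K_2\ge-R^2$ by \eqref{eq:K2}. Apply \eqref{eq:vir} with
\[
\ell(t)=|\log R|+\min(t-T_1,T_2-t).
\]
At $t=T_i$ we have $\|\vec u\|_{\HH(|x|\ge\ell)}\lec R$ and $|\mathcal V|\lec R$. Small solutions stay small by \eqref{eq:well}, so by finite speed of propagation the first bound holds on all of $[T_1,T_2]$. We obtain
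\[
c_1\big(1+T/|\log R|\big)\lec R+R^2T,
\]
which is false for small $R$.
\end{proof}

\subsection{Blowup in the region $r>1$}\label{sec:blow}

Fix $R$ as in Theorem~\ref{thm:onepass}.

\begin{lem}\label{lem:blow}
If $5-p+\e$ is small, no forward global solution has $d\ge R$ and $r>1$ for all large $t$.
\end{lem}

\begin{proof}
By \eqref{eq:y} and Lemma~\ref{lem:var}(a), we would have $\ddot y\ge(p+3)\|\dot u\|_2^2+c$ with $c>0$. Then $y\to\I$ and $y\ddot y\ge\frac{p+3}4\dot y^2$. So $y^{-(p-1)/4}$ would be positive and concave on a half-line and would tend to zero.
\end{proof}

\subsection{Scattering in the region $r<1$}

Here no symmetry is assumed unless it is mentioned. Fix $p_0\in(3,5]$. Call a sequence of solutions $u_n$, with powers $p_n\to p_0$ and on intervals $I_n$, \emph{admissible} if $r(u_n)\le1$ on $I_n$ and $S(u_n;I_n)\to\I$. The value $S=\I$ is allowed. Let $E_c$ be the infimum of $\limsup E(\vec u_n)$ over admissible sequences. It is attained, by a diagonal argument, and the constant sequence $Q$ shows that $E_c\le E(Q)$.

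\begin{prop}\label{prop:crit}
Let $u_n$ be admissible with $\limsup E(\vec u_n)\le E_c$. After translations in space and time and along a subsequence, $I_n$ exhausts $\R$ and $\vec u_n(0)\to\vec U(0)$ in $\HH$. Here $U\ne0$ is a global solution with power $p_0$, energy $E_c$ and $r\le1$, whose trajectory is precompact up to translations.
\end{prop}

\begin{proof}
All solutions below are bounded in $\HH$ by a fixed constant, which fixes $\eta_0$ in Proposition~\ref{prop:pert}(a).

\emph{Step 1.} Suppose that $S(u_n;I_n\cap\{\pm t\ge0\})\to\I$ for both signs, so that $I_n$ exhausts $\R$, and that $\|\psi_n(0)\|_\I\ge\eta_0$. After a translation in $x$ and along a subsequence, $\psi_n(0)\rightharpoonup\Psi(0)\ne0$. Let $U$ be the solution with power $p_0$ and data $\Psi(0)$. We claim that the convergence is strong and that $S(U;\cdot)=\I$ on both half-lines.

Let $\tilde u_n$ be the solution with power $p_n$ and data $\psi_n(0)-\Psi(0)$. At $t=0$, both $r^2$ and $E$ split into the contributions of $U$ and $\tilde u_n$, up to $o(1)$. Suppose the convergence is not strong. By \eqref{eq:well}, along a subsequence both energies are bounded below, so both are at most $E_c-c$ for some $c>0$, and both solutions have $r<1$. By the definition of $E_c$,
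\begin{equation}\label{eq:bothfinite}
S(U;[0,\I))+\sup_nS(\tilde u_n;[0,\I))<\I .
\end{equation}
Since $\tilde u_n\to0$ locally uniformly, for each fixed $T$ we have
\[
|U+\tilde u_n|^{p_n}-|U|^{p_0}-|\tilde u_n|^{p_n}\to0\quad\text{in }L^1([0,T];L^2).
\]
Hence $\psi_n(T)=\Psi(T)+\tilde\psi_n(T)+o(1)$ in $H^1$. As $U$ scatters, the forward free evolution of $\Psi(T)$ is small in $L^8$ for large $T$. Proposition~\ref{prop:pert}(c) now bounds $S(u_n;I_n\cap[T,\I))$, a contradiction.

So the convergence is strong, and $\tilde u_n$ is small. If $S(U;\cdot)$ were finite on a half-line, we would have \eqref{eq:bothfinite}, or its time reverse, and reach the same contradiction.

\emph{Step 2.} Choose times which divide $I_n$ into two parts with $S\to\I$ on each. Move forward to the first time at which $\|\psi_n\|_\I\ge\eta_0$. By Proposition~\ref{prop:pert}(a) this time exists, and $S$ still diverges on both sides of it. Step 1 yields $U$.

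\emph{Step 3.} Let $t_n$ be any sequence of times, and let $s_n\le t_n$ be the last time with $\|\Psi(s_n)\|_\I\ge\eta_0$. It exists by Proposition~\ref{prop:pert}(a). Step 1 applies to $U(s_n+\cdot)$. So translates of $\vec U(s_n)$ converge along a subsequence, to the data of a solution with infinite $S$ on $[0,\I)$. If $t_n-s_n\to\I$ along this subsequence, that solution satisfies $\|\psi\|_\I\le\eta_0$ for $t>0$, which contradicts Proposition~\ref{prop:pert}(a). Thus we may assume that $t_n-s_n$ converges, and then translates of $\vec U(t_n)$ converge.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $p=5$. Let $U\ne0$ be a solution with $E\le E(Q)$, $r\le1$ and momentum $P=\int\dot UU_x\,dx=0$, whose trajectory is precompact up to translations. Then $(Q,0)$ is a limit of translates of points of this trajectory.
\end{lem}

\begin{proof}
Otherwise no such limit is static. By compactness and \eqref{eq:K2}, there is then $c>0$ with $\int_t^{t+1}K_2(U)\ge c$ for all $t$. Let $x(t)$ be the translation parameter. Finite speed of propagation gives $|x(t)|\lec1+|t|$. Use \eqref{eq:vir} on $[0,T]$ with $\ell=CT$ and $C$ large. The error term is $o(1)$ as $T\to\I$. Since $P=0$,
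\[
\mathcal V(t)=\int\big(x\chi_0(x/\ell)-x(t)\big)\dot UU_x\,dx+O(1)=o(T)
\]
by compactness. Thus $cT\le o(T)$, a contradiction.
\end{proof}

\begin{prop}\label{prop:well}
If $5-p+\e$ is small, then every even solution with $E\le E(Q)+\e^2$, which has $d\ge R$ and $r<1$ for all large $t$, scatters to $0$.
\end{prop}

\begin{proof}
Take $p_0=5$. We first show that $E_c=E(Q)$. Suppose that $E_c<E(Q)$, and let $U$ be given by Proposition~\ref{prop:crit}. By Lemma~\ref{lem:rigid}, $P\neq0$. Approximate the data of $U$ by smooth compactly supported data, with solutions $U_n$. The Lorentz transform of $U_n$ with rapidity $\theta$ has energy $E(\vec U_n)\cosh\theta+P(\vec U_n)\sinh\theta$. For a fixed small $\theta$ of the right sign and large $n$, this is at most $E_c-c$. By continuity in $\theta$, the transformed solution still has $r<1$. The $L^8(\R^2)$ norm is Lorentz invariant, so the definition of $E_c$ shows that $\|U_n\|_{L^8(\R^2)}$ is bounded. Hence $U\in L^8(\R^2)$, which is impossible for a nonzero precompact trajectory.

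If the proposition failed, Proposition~\ref{prop:pert}(b) would give an admissible sequence of even solutions with $d\ge R$ and $\limsup E\le E(Q)=E_c$. By evenness, all spatial translations in Proposition~\ref{prop:crit} are bounded and can be omitted. The limit $U$ is even, so $P=0$, and it has $d\ge R$ at all times. This contradicts Lemma~\ref{lem:rigid}.
\end{proof}

\section{Perturbation theory near zero}\label{sec:zero}

In this section $3<p\le5$ and $F(u)=|u|^p$. Lebesgue norms and integrals are taken over $\R^2$ unless stated otherwise. All constants are locally uniform in $p$. We set
\begin{equation}\label{eq:exps}
\ga=\frac{p-3}8\in\Big(0,\frac14\Big],\qquad \frac2q=1-\ga ,
\end{equation}
so that H\"older's inequality gives $\int|a|^{p-3}|bc|\le\|a\|_8^{p-3}\|b\|_q\|c\|_q$. It is important that $q>2$.

We use the spaces of \cite{KT,HHK}. For a Hilbert space $H$, the space $V^2H$ consists of right-continuous functions $\R\to H$ which vanish at $-\I$ and have finite $2$-variation. Such functions have a limit at $+\I$. The space $U^sH$ is the atomic space generated by step functions $\sum1_{[t_i,t_{i+1})}h_i$ with $\sum\|h_i\|^s=1$. The images of these spaces under $e^{it\om}$ are denoted by $V^2_\om H$ and $U^s_\om H$. We need two facts from \cite[Section 2]{HHK}: the embeddings $U^2\subset V^2\subset U^s$ for $s>2$, and the duality bound
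\begin{equation}\label{eq:dual}
\Big\|\int_{-\I}^tG\,dt'\Big\|_{U^2H}\lec\sup_{\|g\|_{V^2H}\le1}\Big|\int_\R\LR{G,g}_H\,dt\Big|,\qquad G\in L^1(\R;H).
\end{equation}
Any $L^s(\R^2)$ estimate for free waves, for a linear or bilinear expression acting at fixed time, extends to $U^s_\om$ by summing over the steps of the atoms. For $s>2$ it therefore extends to $V^2_\om$. We refer to this as \emph{transference}.

Let
\[
\DD G=-i\int_{-\I}^te^{i(t-t')\om}\om^{-1}G(t')\,dt' .
\]
The main estimate is the following. The coefficient $\sgn x$ is needed only in Section~\ref{sec:soliton}.

\begin{prop}\label{prop:nonlin}
Let $\psi\in V^2_\om H^1$ have compact support in time. Let $\zeta=1$, or let $\zeta=\sgn x$ and $\psi$ be odd in $x$. Then
\[
\big\|\DD\big(\zeta F(\Re\psi)\big)\big\|_{U^2_\om H^1}\lec\|\psi\|_8^{\ga}\,\|\psi\|_{V^2_\om H^1}^{p-\ga}.
\]
\end{prop}

\subsection{Decomposition in rapidity}

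Write the spatial frequency as $\sinh\theta$. Let $P_j$, $j\in\Z$, be the multipliers given by a smooth partition of unity in $\theta$, consisting of the integer translates of an even function supported in $[-\frac34,\frac34]$. Put $Y=V^2_\om H^{1/2}$. A \emph{piece of index $j$} is a function $f\in Y\cap L^2(\R^2)$ with frequencies in $|\theta-j|\le\frac34$. We set
\[
[f]=\|f\|_Y^{1-\ga}\|f\|_8^\ga .
\]
This quantity is invariant under space-time translations.

A free wave can be written as
\begin{equation}\label{eq:free}
f=\int_\R e^{i(t\cosh\theta+x\sinh\theta)}a(\theta)\,d\theta,\qquad\|f(0)\|_{H^{1/2}}^2=2\pi\|a\|_{L^2(\R)}^2,
\end{equation}
and Lorentz transformations translate $a$. The Strichartz estimate at unit frequency and transference therefore give, for pieces of any index,
\begin{equation}\label{eq:Str}
\|f\|_s\lec\|f\|_Y\quad(6\le s\le\I),\qquad \|f\|_8\lec[f]\lec\|f\|_Y .
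\end{equation}

Fix a Schwartz function $\kappa$ on $\R$ with integral one and Fourier support in $[-1,1]$. Let $\kappa_j=T_j^{-1}\kappa(\cdot/T_j)$, where $T_j=C_0e^{|j|}$ and $C_0$ is a large constant. Split a piece of index $j$ as
\[
f=f^\flat+f^\sharp,\qquad f^\flat(t)=\int_\R\kappa_j(t')e^{it'\om}f(t-t')\,dt' .
\]
On pieces of index $j$, the operator $e^{it'\om}$ is a convolution in $x$ with a kernel of $L^1$ norm $O(\LR{t'/T_j})$. For $j\ne0$ this is seen after factoring out the translation $e^{it'|\p_x|}$. Hence $[f^\flat]+[f^\sharp]\lec[f]$. The definition of the $2$-variation gives
\[
\|e^{it'\om}f(\cdot-t')-f\|_2^2\lec|t'|e^{-|j|}\|f\|_Y^2,
\]
and therefore
\begin{equation}\label{eq:mod}
\|f^\sharp\|_2+e^{|j|}\|(\p_t-i\om)f^\flat\|_{L^2\cap L^\I}\lec\|f\|_Y .
\end{equation}
By interpolation, $\|f^\sharp\|_s\lec[f]$ for $\frac18\le\frac1s\le\frac12-\frac{3\ga}8$, and $\|f\|_s\lec[f]$ for $\frac18\le\frac1s\le\frac16-\frac\ga{24}$. So for arbitrary pieces,
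\begin{equation}\label{eq:sharp}
\|f^\sharp g\|_q\lec[f][g],\qquad\|f^\sharp g_1g_2g_3\|_{q/2}\lec[f][g_1][g_2][g_3].
\end{equation}

For $m\in\Z$, \emph{frame $m$} is the system of coordinates
\[
z=(z_1,z_2)=\tfrac12\big(e^m(t+x),\,e^{-m}(t-x)\big),
\]
with dual variable $\xi=(\xi_1,\xi_2)$. Its Jacobian does not depend on $m$. The phase in \eqref{eq:free} becomes $e^{\theta-m}z_1+e^{m-\theta}z_2$, and the mass shell is $\xi_1\xi_2=1$. For large $C_0$, every $f^\flat$ has Fourier support in $\{|\xi_1\xi_2-1|\le\frac14\}$, in every frame. If $|j-m|\le3$, then in frame $m$ the support lies in a fixed compact subset $\Gamma$ of that set. We also define
\[
\Sigma=\{|\xi_1\xi_2-1|\le\tfrac13\}=-\Sigma .
\]

\subsection{Cancellation on plane waves}

We work in a fixed frame $m$. Put $\varrho=0$ if $\zeta=1$, and $\varrho=\LR{e^{-|m|}x}^{-2}$ if $\zeta=\sgn x$. For $w,f\in L^2$ with Fourier support in $\Gamma$, define the null forms
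\begin{align*}
n^+_{w,f}(z,z')&=w(z)\nabla f(z')-\nabla w(z)f(z'),\\
n^-_{w,f}(z,z')&=\bar w(z)\nabla f(z')+\nabla\bar w(z)f(z'),
\end{align*}
and the local quantities
\begin{align*}
A_f(Z)&=\sup_z\LR{z-Z}^{-3}|f(z)|,\\
N_{w,f}(Z)&=\sup_{z,z',\pm}\LR{z-Z}^{-3}\LR{z'-Z}^{-3}|n^\pm_{w,f}(z,z')|+(\varrho A_wA_f)(Z).
\end{align*}
By Bernstein's inequality, $N_{w,f}\lec A_wA_f$. The null forms vanish when $w$ and $f$ are plane waves with the same frequency. Sans-serif letters denote real parts: $\sw=\Re w$, $\sff=\Re f$, and so on.

\begin{lem}\label{lem:cancel}
Let $w,f,g\in L^2$ have Fourier support in $\Gamma$, and let $h\in L^2\cap L^\I$ have Fourier support in $\Sigma$. Then
\begin{align}
\Big|\int\zeta F'(\sw)\,\sff\,\sh\Big|&\lec\int A_w^{p-3}\,N_{w,f}\,A_w|h|,\label{eq:c1}\\
\Big|\int\zeta F''(\sw)\,\sff\,\sg\,\sh\Big|&\lec\int A_w^{p-3}\big(N_{w,f}A_g+N_{w,g}A_f\big)|h|,\label{eq:c2}\\
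\Big|\int\zeta F'(\sw)\,\sff\,\sg\Big|&\lec\int A_w^{p-3}\,N_{w,f}\,N_{w,g}.\label{eq:c3}
\end{align}
\end{lem}

\begin{proof}
Let $\Gamma'\subset\Sigma$ be a compact neighborhood of $\Gamma$. If $\xi\in\Gamma'$ and $l\in\Z$, the product of the coordinates of $2l\xi$ is either $0$ or at least $\frac83l^2$. Since $|2l\xi|\lec|l|$, the set $2\Z\xi$ has distance at least some $c_0>0$ from $\Sigma$. Choose a real Schwartz function $\chi$ with $\int\chi=1$ and Fourier support in $|\xi|\le c_0/2$. Then
\begin{equation}\label{eq:orth}
\int\chi(z)\,\Phi(\xi\cdot z)\,b(z)\,dz=0
\end{equation}
whenever $\xi\in\Gamma'$, $\Phi$ is continuous and $\pi$-periodic, and $b$ is bounded with Fourier support in $\Sigma$.

Insert $1=\int\chi(z-Z)\,dZ$ into each integral, and fix $Z$. Translate $Z$ to the origin. By homogeneity we may assume that $A_w=A_f=A_g=1$ there. Put $\sigma_f=N_{w,f}(0)$, $\sigma_g=N_{w,g}(0)$ and $\sigma=\min(\sigma_f,\sigma_g)$. For \eqref{eq:c1}, take $g=f$.

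\emph{Approximation by plane waves.} Let $z_w$ be a point where the supremum defining $A_w(0)$ is attained, and put $\alpha_w=\nabla w(z_w)/w(z_w)$. Define $z_f$ and $\alpha_f$ likewise. These complex vectors are bounded. Evaluating $n^\pm_{w,f}$ at $z=z_w$, at $z'=z_f$, or at both, we get
\begin{gather*}
|\nabla f-\alpha_wf|\le\sigma_f\LR z^3,\qquad|\nabla w-\alpha_fw|\le\sigma_f\LR z^3,\\
|\alpha_f-\alpha_w|\le\sigma_f,\qquad|\alpha_f+\bar\alpha_w|\le\sigma_f .
\end{gather*}
The same holds with $g$ in place of $f$. In particular $|\Re\alpha_w|\le\sigma$. With $\xi=\Im\alpha_w$ it follows that
\begin{equation}\label{eq:ode}
|\nabla w-i\xi w|\lec\sigma\LR z^3,\quad|\nabla f-i\xi f|\lec\sigma_f\LR z^3,\quad|\nabla g-i\xi g|\lec\sigma_g\LR z^3 .
\end{equation}
If $\xi\notin\Gamma'$, then $\nabla-i\xi$ is elliptic on $\Gamma$, so $w$ is the convolution of $\nabla w-i\xi w$ with a uniformly Schwartz kernel. Then $\sigma\gtrsim1$, and \eqref{eq:ode} holds for every $\xi\in\Gamma$. We may thus assume that $\xi\in\Gamma'$.

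Let $w_0=w(0)e^{i\xi\cdot z}$ and $w_1=w-w_0$, and split $f$ and $g$ in the same way. Integrating \eqref{eq:ode} gives
\[
|w_1|\lec\sigma\LR z^4,\qquad|f_1|\lec\sigma_f\LR z^4,\qquad|g_1|\lec\sigma_g\LR z^4 .
\]
The functions $\sw_1,\sff_1,\sg,\sh$ are bounded and have Fourier support in $\Sigma$.

\emph{Cancellation.} Since $F'$ is odd and $F''$ is even, the products
\[
F'(\sw_0)\sff_0,\qquad F'(\sw_0)\sg_0,\qquad F''(\sw_0)\sff_0\sg_0
\]
are $\pi$-periodic functions of $\xi\cdot z$. Using $|F'''(u)|\lec|u|^{p-3}$, we expand
\begin{align*}
F'(\sw)\sff\,\sh&=F'(\sw_0)\sff_0\,\sh+O\big(\sigma_f\LR z^C|h|\big),\\
F''(\sw)\sff\sg\,\sh&=F''(\sw_0)\sff_0\sg_0\,\sh+O\big((\sigma_f+\sigma_g)\LR z^C|h|\big),\\
F'(\sw)\sff\sg&=F'(\sw_0)\sff_0\,\sg+F'(\sw_0)\sg_0\,\sff_1+F''(\sw_0)\sff_0\sg_0\,\sw_1+O\big(\sigma_f\sigma_g\LR z^C\big).
\end{align*}
By \eqref{eq:orth}, every explicit term on the right integrates to zero against $\chi$.

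If $\zeta=\sgn x$, then $\zeta(z)=\zeta(Z)$ unless $|z-Z|\gtrsim e^{-|m|}|x(Z)|$. As $\chi$ decays rapidly, replacing $\zeta(z)$ by $\zeta(Z)$ produces an error carrying a factor $\varrho(Z)^2\le\sigma_f\sigma_g$. This has the same form as the errors above.

Finally, undo the normalization and integrate in $Z$. The values of $A$ and $N$ at $Z$ and at $z$ differ at most by a factor $C\LR{z-Z}^C$, which $\chi$ absorbs. This gives the three estimates.
\end{proof}

\subsection{Bilinear estimates}

\begin{lem}\label{lem:bil}
Let $f,g$ be pieces of indices $j,n$, and let $A$ and $N$ be taken in frame $m$.
\begin{enumerate}
\item[(a)] If $|j-n|\ge2$, then $\|fg\|_q\lec e^{-|j-n|/4}[f][g]$. If also $|j-m|\le3$, the same bound holds for $\|A_{f^\flat}\,g\|_q$.
\item[(b)] Let $|j-m|\le3$ and $|n-m|\le3$. If $\zeta=\sgn x$ and $j=0$, assume that $f$ is odd in $x$. Then $\|N_{f^\flat,g^\flat}\|_q\lec[f][g]$.
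\end{enumerate}
\end{lem}

\begin{proof}
Define $q_0$ by $\frac1q=\frac{1-\ga}{q_0}+\frac\ga4$. Then $q_0>2$ and $\frac{1-\ga}{q_0}\ge\frac14$. If $\varphi$ has Fourier support in $\Gamma$, then reproducing it with a Schwartz kernel gives
\begin{equation}\label{eq:max}
A_\varphi(Z)^s\lec\int\LR{z-Z}^{-3s}|\varphi(z)|^s\,dz,\qquad s\ge1 .
\end{equation}
The analogous bound on $\R^4$ holds for the supremum in $N$. In particular, all the expressions in the lemma are bounded in $L^4$ by $C\|f\|_8\|g\|_8$. It suffices to bound them in $L^{q_0}$ by $Ce^{-|j-n|/q_0}\|f\|_Y\|g\|_Y$.

The maps $(\theta,\theta')\mapsto(\cosh\theta',\sinh\theta')\pm(\cosh\theta,\sinh\theta)$ are at most two-to-one off the diagonal, with Jacobian $|\sinh(\theta-\theta')|$. Consider a bilinear expression with symbol $b(\theta,\theta')$ in two free waves \eqref{eq:free}, the first of which may be conjugated. By Plancherel, its squared $L^2$ norm is at most
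\begin{equation}\label{eq:Planch}
C\iint\frac{|b(\theta,\theta')|^2}{|\sinh(\theta-\theta')|}\,|a(\theta)|^2|a'(\theta')|^2\,d\theta\,d\theta' .
\end{equation}
For (a), take $b=1$, interpolate with $L^\I$, and use transference. The version with $A_{f^\flat}$ follows from \eqref{eq:max} and translation invariance.

For (b), let $\Lambda$ be the spatial multiplier with symbol $i(e^{\theta-m},e^{m-\theta})$. By \eqref{eq:mod}, $\nabla f^\flat-\Lambda f^\flat$ is bounded in $L^2\cap L^\I$ by $C\|f\|_Y$, and likewise for $g$. So we may replace $\nabla$ by $\Lambda$ in $n^\pm(z,z)$. The resulting symbols are $O(|\theta-\theta'|)$. Thus \eqref{eq:Planch}, interpolation and transference bound $n^\pm(z,z)$ in $L^{q_0}$. By translation invariance the same bound holds for $n^\pm(z,z+z')$, uniformly in $z'$. This controls the supremum in $N$.

For the remaining term, \eqref{eq:max} and $q_0>2$ give
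\[
\|\varrho A_{f^\flat}A_{g^\flat}\|_{q_0}\lec\|\varrho f^\flat\|_{q_0}\|g^\flat\|_\I .
\]
For a free wave of index $j$, Plancherel in $t$ bounds $\int_\R|f(t,x)|^2dt$ by $Ce^{-|j|}\|a\|_{L^2}^2$ if $j\ne0$, and by $Cx^2\|a\|_{L^2}^2$ if $j=0$ and $f$ is odd. In both cases $\|\varrho f\|_2\lec\|a\|_{L^2}$. Interpolation and transference finish the proof.
\end{proof}

\subsection{The nonlinear estimate}

\begin{lem}\label{lem:core}
Let $w=\sum_jw_j$, where $w_j$ is a piece of index $j$ with $[w_j]\le\beta e^{-|j|/3}$. If $\zeta=\sgn x$, assume that the piece of index $0$ is odd in $x$. Then for all pieces $f,g$ of indices $m,n$,
\[
\Big|\int\zeta F'(\sw)\,\sff\,\sg\Big|\lec\beta^{p-1}e^{-(|m|+|n|)/8}[f][g].
\]
\end{lem}

\begin{proof}
Normalize $\beta=[f]=[g]=1$. The function $w_*=\sum_j(|w_j|+|w_j^\flat|)$ is bounded in $L^8$. Lemma~\ref{lem:bil}(a) gives
\begin{equation}\label{eq:far}
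\sum_{|j-m|\ge2}\|w_jf\|_q\lec e^{-|m|/4},\qquad\sum_{|j-n|\ge2}\|w_jg\|_q\lec e^{-|n|/4}.
\end{equation}
We use H\"older's inequality with the exponents \eqref{eq:exps} throughout.

\emph{Case 1: $|m-n|\le2$.} Let $w'=\sum_{|j-m|\le3}w_j$. Taylor's formula gives
\[
F'(\sw)=F'(\sw')+\sum_{|j-m|\ge4}F''(\sw')\sw_j+O\big(w_*^{p-3}|w-w'|^2\big).
\]
By \eqref{eq:far}, the remainder contributes $O(e^{-(|m|+|n|)/4})$. In the other terms, replace every piece by its $\flat$ part. Each error is bounded by $w_*^{p-3}$ times a product of four pieces, of which at least one is a $\sharp$ part and at least one comes from $w'$. By \eqref{eq:sharp}, these errors sum to $O(e^{-|m|/3})$. To the terms that remain we apply \eqref{eq:c3}, and \eqref{eq:c2} with $h=w_j^\flat$, in frame $m$. By Lemma~\ref{lem:bil} they are also $O(e^{-|m|/3})$. This suffices, since $|m-n|\le2$.

\emph{Case 2: $|m-n|\ge3$.} Let $w'=\sum_{|j-m|\le1}w_j$ and $w''=\sum_{|j-n|\le1}w_j$. For real $a,b,c$ we have
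\[
|F'(a+b+c)-F'(a)-F'(b)|\lec(|a|+|b|+|c|)^{p-3}(|b|+|c|)(|a|+|c|).
\]
Take $a=\sw'$, $b=\sw''$ and $c=\sw-a-b$. Pair $|b|+|c|$ with $f$, and $|a|+|c|$ with $g$. By \eqref{eq:far}, we may replace $F'(\sw)$ by $F'(\sw')+F'(\sw'')$. By symmetry it is enough to treat $\int\zeta F'(\sw')\sff\sg$.

First replace $w'$ and $f$ by their $\flat$ parts. Each error is bounded by $w_*^{p-3}$ times two products of two pieces. One product consists of parts of $w'$ and $f$ and contains a $\sharp$ part, so it is $O(e^{-|m|/3})$ in $L^q$ by \eqref{eq:sharp}. The other consists of $g$ and a piece of $w'$ or of $w'^\flat$, so it is $O(e^{-|n|/4})$ in $L^q$ by Lemma~\ref{lem:bil}(a).

Next split $g=g^\flat+g^\sharp$. By \eqref{eq:c1} in frame $m$ and Lemma~\ref{lem:bil}, the contribution of $g^\flat$ is $O(e^{-|m|/3}e^{-|n|/4})$. By \eqref{eq:sharp}, that of $g^\sharp$ is $O(e^{-2|m|/3})$, which suffices if $|n|\le|m|$.

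If $|n|>|m|$, write $g^\sharp=e^{-|n|}\p_xG^\sharp$, where $G$ is a piece with $[G]\lec1$, and integrate by parts in $x$. A derivative falling on $w'^\flat$ or $f^\flat$ costs $e^{|m|}$, so these terms are
\[
O\big(e^{|m|-|n|}e^{-2|m|/3}\big)=O\big(e^{-2|n|/3}\big).
\]
If $\zeta=\sgn x$ there is also a boundary term at $x=0$. For a piece $\varphi$ of index $j$, Bernstein's inequality gives $\|\varphi(\cdot,0)\|_{L^s(\R)}\lec e^{|j|/s}\|\varphi\|_s$. In the H\"older estimate behind \eqref{eq:sharp}, the factor $G^\sharp$ is placed in $L^s$ with some $s\ge2$. Using the same exponents on the line $x=0$, we bound the boundary term by
\[
Ce^{-|n|}\,e^{|n|/s+|m|(1-1/s)}\,e^{-2|m|/3}\lec e^{-|n|/2}.
\]
Both bounds are sufficient.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonlin}]
Let $u=\Re\psi$, $X=\|\psi\|_{V^2_\om H^1}$ and $\beta=C\|\psi\|_8^\ga X^{1-\ga}$. Then
\[
\|P_j\psi\|_Y\lec e^{-|j|/2}X,\qquad[P_j\psi]\le\beta e^{-|j|/3}.
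\]
By \eqref{eq:dual}, the norm of $P_n\DD(\zeta F(u))$ in $U^2_\om H^{1/2}$ is controlled by the supremum of $|\int\zeta F(u)\sg|$ over pieces $g$ of index $n$ with $\|g\|_Y\le1$. We claim that
\begin{equation}\label{eq:goal}
\Big|\int\zeta F(u)\,\sg\Big|\lec\beta^{p-1}Xe^{-5|n|/8}.
\end{equation}
Multiplying by $e^{|n|/2}$ and summing over $n$ then proves the proposition, since $\|\psi\|_8\lec X$.

For $n=0$, write $F(u)=F'(u)u/p$, decompose the last factor into pieces, and apply Lemma~\ref{lem:core}. For $n\ne0$, let $u_<=\Re\sum_{|j|\le|n|}P_j\psi$ and $u_>=u-u_<$. Then
\[
\int\zeta F(u)\,\sg=\int_0^1\!\!\int\zeta F'(u_<+su_>)\,u_>\,\sg\;ds-\int\zeta F'(u_<)\,\p_xu_<\,\p_x^{-1}\sg .
\]
There is no boundary term, because $u_<$ is odd when $\zeta=\sgn x$. Decompose $u_>$ and $\p_xu_<$ into pieces. Lemma~\ref{lem:core} bounds the right side by
\[
C\beta^{p-1}X\sum_me^{-(|m|+|n|)/8}\,e^{-|m|/2}\min\big(1,e^{|m|-|n|}\big),
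\]
which gives \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pert}}

By time reversal and exhaustion, it suffices to prove the estimates on bounded intervals $I=[t_0,T)$. The quantity $X=\|1_I\psi\|_{V^2_\om H^1}$ is finite and continuous in $T$, because $e^{-it\om}\psi$ is Lipschitz with values in $H^1$. By \eqref{eq:psi} and Proposition~\ref{prop:nonlin},
\[
X\lec B+S(u;I)^\ga X^{p-\ga},\qquad S(u;I)\lec\|\psi\|_{L^\I(I\times\R)}^{1/4}X^{3/4}.
\]
By continuity in $T$,
\begin{equation}\label{eq:apriori}
X\lec B\quad\text{if }S(u;I)\text{ or }\|\psi\|_{L^\I(I\times\R)}\text{ is small depending on }B .
\end{equation}
This proves (a). Under the assumption of (b), it shows that $e^{-it\om}\psi$ has finite $2$-variation near $t=\I$. So it converges in $H^1$, which proves (b).

For (c) we may take $t_0=0$ and assume that $\de$ is small depending on $B$. Split $I$ into at most $1+(B/\de)^8$ consecutive intervals $I_i$ with $S(\tilde u;I_i)\le\de$. By continuity in $T$, it is enough to assume that $\|\psi-\tilde\psi\|_{L^8(I\times\R)}\le\de$ and to improve this bound. By \eqref{eq:apriori}, both solutions are then $O(B)$ in $V^2_\om H^1$ on each $I_i$. Put
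\[
h=e^{it\om}(\psi-\tilde\psi)(0),\qquad \varphi=\psi-\tilde\psi-h,\qquad a_i=\sup_j\|1_{I_i}P_j\varphi\|_Y,\qquad a_0=0 .
\]
We have
\[
F(u)-F(\tilde u)=\int_0^1F'\big(su+(1-s)\tilde u\big)\,ds\;\Re(\varphi+h).
\]
Apply \eqref{eq:dual} and Lemma~\ref{lem:core} with $\beta\lec B\de^\ga$. Since $[1_{I_i}P_m\varphi]\lec a_i$ and $[1_{I_i}P_mh]\lec B\eta^\ga$, we get
\[
a_i\lec a_{i-1}+(B\de^\ga)^{p-1}(a_i+B\eta^\ga).
\]
For small $\de$ this gives $a_i\le C(B,\de)\eta^\ga$ for all $i$. By \eqref{eq:Str},
\[
\|\varphi\|_{L^8(I_i\times\R)}\lec\sum_j\min\big(a_i,Be^{-|j|/2}\big),
\]
which tends to zero with $\eta$. Hence $\|\psi-\tilde\psi\|_{L^8(I\times\R)}\le\de/2$ for small $\eta$. \qed

\section{Perturbation theory near the soliton}\label{sec:soliton}

Proposition~\ref{prop:nonlin} concerns the free evolution, which has a threshold resonance. The resonance is absent on odd functions. We will therefore compare the even perturbation of $Q$ with an odd function, which agrees with it up to sign away from the origin.

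\subsection{Local decay estimates}

The following estimate is of a standard type; compare \cite{Miz} and \cite[Section 3]{KNS}.

\begin{lem}\label{lem:kato}
Let $p>3$. Let $H$ be either $1-\p_x^2$ on odd functions, or $L_+$ on even functions orthogonal to $\rho$. If $\ddot w+Hw=G$ on $[0,T]$, then uniformly in $T$,
\[
\|\vec w\|_{L^\I_t\HH}+\|\LR x^{-2}w\|_{L^2_tH^1_x}\lec\|\vec w(0)\|_\HH+\|\LR x^2G\|_{L^2_{t,x}} .
\]
\end{lem}

\begin{proof}
Let $f_\pm(x,\xi)$ be the Jost solutions of $L_+f=(1+\xi^2)f$, and let $W(\xi)$ be their Wronskian. For $\Im\xi\ge0$ and $l=0,1$ one has $|e^{\mp i\xi x}\p_x^lf_\pm|\lec\LR\xi^l\LR x$, see \cite{DT}. There is no threshold resonance and no eigenvalue in $[\frac12,\I)$, so $|W(\xi)|\gtrsim\LR\xi$ whenever $1+\xi^2\ge\frac12$.

For these energies the resolvent kernel, which is $\pm f_+(x,\xi)f_-(x',\xi)/W$ for $x\ge x'$, is $O(\LR x\LR{x'})$ together with its $x$-derivative. For real $\xi$, the generalized eigenfunctions $2i\xi f_\pm/W$ have $l$-th derivative $O(|\xi|\LR\xi^{l-1}\LR x)$. The same bounds are explicit for $1-\p_x^2$ on odd functions. At energies below $\frac12$, the resolvent of $H$ is uniformly bounded from $L^2$ to $H^1$.

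The bound on the eigenfunctions and Plancherel in $t$ give
\[
\|\LR x^{-2}\p_x^le^{it\sqrt H}\varphi\|_{L^2_{t,x}}\lec\|\varphi\|_{H^l},\qquad l=0,1 .
\]
This proves the lemma for $G=0$. Its dual, for $l=0$, bounds the Duhamel term in $L^\I_t\HH$. The weighted bound for the Duhamel term follows from the resolvent bounds by Plancherel in $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:scat}}

(i) Small data give global solutions which stay small in $\HH$, by \eqref{eq:well}. They scatter by Proposition~\ref{prop:pert}(a) and (b). Next let $u$ be bounded in $\HH$ with $\|u(t)\|_\I\to0$. Since $\ddot u$ is bounded in $H^{-1}$, we get $\vec u(t_n,\cdot+x_n)\rightharpoonup0$ for all $t_n\to\I$ and $x_n\in\R$. Hence $\|\psi(t)\|_\I\to0$, and Proposition~\ref{prop:pert} applies again. The converse holds because free waves of finite energy tend to zero in $L^\I$.

(ii) The function $v=u-Q$ satisfies
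\[
\ddot v+L_+v=|v|^p+N,\qquad N=|Q+v|^p-Q^p-pQ^{p-1}v-|v|^p .
\]
Considering $|v|\le Q$ and $|v|\ge Q$ separately shows that $|N|\lec Qv^2$. Fix a smooth, odd, nondecreasing function $\vartheta$ with $\vartheta(x)=1$ for $x\ge1$. Then $\tilde v=\vartheta v$ is odd. Let $\tilde\psi=\tilde v-i\om^{-1}\p_t\tilde v$, and for $T>0$ put
\[
X=\|1_{[0,T)}\tilde\psi\|_{V^2_\om H^1},\qquad D=\|\LR x^{-2}v\|_{L^2([0,T];H^1)} .
\]
Let $b$ be the solution of
\[
b_{tt}-b_{xx}+b=(\sgn x)|\tilde v|^p,\qquad \vec b(0)=0 .
\]
It is odd. By Proposition~\ref{prop:nonlin}, the function $b-i\om^{-1}\dot b$ has norm $O(X^p)$ in $U^2_\om H^1$ on $[0,T)$. Applying Lemma~\ref{lem:kato} to each step of an atom gives
\begin{equation}\label{eq:b}
\|\LR x^{-2}b\|_{L^2([0,T];H^1)}\lec X^p .
\end{equation}

The odd function $\tilde v-b$ solves the free equation with source
\[
G_1=\vartheta(pQ^{p-1}v+N)-2\vartheta'v_x-\vartheta''v+\big(\vartheta-|\vartheta|^p\sgn x\big)|v|^p,
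\]
and $\|\LR x^2G_1\|_{L^2_{t,x}}\lec D$. Apply Lemma~\ref{lem:kato} to the Duhamel integral over each interval of a partition of $[0,T]$, and sum the squares. This bounds the $2$-variation, and we obtain
\begin{equation}\label{eq:X}
X\lec\nu+D+X^p .
\end{equation}

The even function $v-\vartheta b$ solves $(\p_t^2+L_+)(v-\vartheta b)=G_2$, where
\[
G_2=N+(1-|\vartheta|^{p+1})|v|^p+2\vartheta'b_x+\vartheta''b+pQ^{p-1}\vartheta b .
\]
By \eqref{eq:b}, $\|\LR x^2G_2\|_{L^2_{t,x}}\lec\nu D+X^p$. Write $v=\la\rho+w$ with $w\perp\rho$. The projection onto $\rho^\perp$ is bounded on the weighted spaces, so Lemma~\ref{lem:kato} and \eqref{eq:b} give
\[
\|\LR x^{-2}w\|_{L^2([0,T];H^1)}\lec\nu+\nu D+X^p .
\]
Also $\ddot\la-k^2\la=O(\nu\|\LR x^{-2}v\|_{L^2_x})$ and $|\la|+|\dot\la|\lec\nu$. Multiplying by $\la$ and integrating by parts yields $\int_0^T\la^2dt\lec\nu^2+\nu D^2$. Thus, for small $\nu$,
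\begin{equation}\label{eq:D}
D\lec\nu+X^p .
\end{equation}
By \eqref{eq:X}, \eqref{eq:D} and continuity in $T$, we have $X+D\lec\nu$ for all $T$.

The bound on $X$ gives $\varphi\in H^1$ with $\tilde\psi(t)=e^{it\om}\varphi+o(1)$ in $H^1$. For $\chi\in C_c^\I(\R)$,
\[
\frac d{dt}\int\chi^2v\dot v\,dx=\int\chi^2\dot v^2\,dx+O\big(\|\LR x^{-2}v\|_{H^1}^2\big).
\]
Together with the bound on $D$, this shows that $\int\chi^2(\dot v^2+v_x^2+v^2)\,dx$ is integrable in time. It is also Lipschitz in time, so it tends to zero. Therefore
\[
\vec v=\vartheta^2\vec v+o(1)=\vartheta\,(\tilde v,\p_t\tilde v)+o(1)\quad\text{in }\HH .
\]
Finally, write $\varphi=\varphi_++\varphi_-$ according to the sign of the frequency. By nonstationary phase and density, the energy of $\Re e^{it\om}\varphi_\pm$ outside $\{\mp x\ge1\}$ tends to zero. Hence $v$ approaches the free wave $\Re e^{it\om}(\varphi_--\varphi_+)$ in $\HH$. \qed

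\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:compact}}

Choose $p_*$ and $\e$ so that the results of Section~\ref{sec:global} apply. For the given $p$, decrease $\e$ so that $\e\ll\nu$. Let $u$ be an even forward global solution with $E(\vec u)<E(Q)+\e^2$.

If $d\le\de_0$ for all large $t$, then $u$ scatters to $Q$ by Lemma~\ref{lem:hyp}(b) and Theorem~\ref{thm:scat}(ii). Otherwise Theorem~\ref{thm:onepass} shows that $d>R$ for all large $t$, and then the sign of $r-1$ is eventually constant. By Lemma~\ref{lem:blow} it is negative, and by Proposition~\ref{prop:well} the solution scatters to $0$. This proves the trichotomy.

To realize the nine cases, let $\la_\pm=\frac12(\la\pm\dot\la/k)$. Take data with $w=\dot w=0$ and $|\la_\pm(0)|\le\e'\ll\min(\e,R)$. By Lemma~\ref{lem:hyp}(a), as long as $d\le\de_0$,
\[
\dot\la_\pm=\pm k\la_\pm+O\big(\de_0(|\la|+\e')\big).
\]
If $|\la_+(0)|=\e'$, then $|\la_-|\le|\la_+|$ persists and $|\la_+|$ grows exponentially until $d=\de_0$. By Lemma~\ref{lem:hyp}(c) and Theorem~\ref{thm:onepass}, the solution then blows up if $\la_+(0)>0$ and scatters to $0$ if $\la_+(0)<0$. In the same way, $\la_-(0)=\pm\e'$ determines the behavior in backward time. This gives four of the cases.

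Now fix $\la_-(0)=\pm\e'$ and vary $\la_+(0)$ in $[-\e',\e']$. The values for which the solution reaches $\{d>\de_0,\ r>1\}$ in forward time form a nonempty, relatively open set. So do those for which it reaches $\{d>\de_0,\ r<1\}$, and the two sets are disjoint by Theorem~\ref{thm:onepass}. Some value lies in neither set, and the corresponding solution scatters to $Q$. This gives two more cases, time reversal gives another two, and $u=Q$ is the ninth.

For the corollary, suppose that one of the solutions in question does not scatter. By Proposition~\ref{prop:pert}(b), it forms a constant admissible sequence with $p_0=p$. Thus $E_c<E(Q)$, and Proposition~\ref{prop:crit} provides the required solution. \qed

\begin{thebibliography}{99}

\bibitem{CDKP} G.~Chen, G.~Y.~Diebou, A.~Kairzhan, F.~Pusateri, \emph{Global dynamics for the 1d quartic Klein-Gordon equation with an internal mode}, arXiv:2610.06456.

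\bibitem{DT} P.~Deift, E.~Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979).

\bibitem{GS} Z.~Guo, J.~Shen, \emph{Scattering for the quadratic Klein-Gordon equations}, NoDEA 27 (2020).

\bibitem{HHK} M.~Hadac, S.~Herr, H.~Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009); erratum 27 (2010).

\bibitem{HN} N.~Hayashi, P.~Naumkin, \emph{Scattering operator for nonlinear Klein-Gordon equations}, Commun. Contemp. Math. 11 (2009).

\bibitem{IMN} S.~Ibrahim, N.~Masmoudi, K.~Nakanishi, \emph{Scattering threshold for the focusing nonlinear Klein-Gordon equation}, Anal. PDE 4 (2011).

\bibitem{IT} M.~Ifrim, D.~Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023).

\bibitem{KP} A.~Kairzhan, F.~Pusateri, \emph{Asymptotic stability near the soliton for quartic Klein-Gordon in 1D}, Pure Appl. Anal. 5 (2023).

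\bibitem{KM} C.~Kenig, F.~Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation}, Acta Math. 201 (2008).

\bibitem{KSV} R.~Killip, B.~Stovall, M.~Vi\c san, \emph{Scattering for the cubic Klein-Gordon equation in two space dimensions}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{KT} H.~Koch, D.~Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{KMM} M.~Kowalczyk, Y.~Martel, C.~Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022).

\bibitem{KNS} J.~Krieger, K.~Nakanishi, W.~Schlag, \emph{Global dynamics above the ground state energy for the one-dimensional NLKG equation}, Math. Z. 272 (2012); arXiv:1011.1776.

\bibitem{KS} J.~Krieger, W.~Schlag, \emph{Stable manifolds for all monic supercritical focusing nonlinear Schr\"odinger equations in one dimension}, J. Amer. Math. Soc. 19 (2006).

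\bibitem{Li} P.-L.~Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, I, II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{MS} S.~Masaki, J.~Segata, \emph{Modified scattering for the quadratic nonlinear Klein-Gordon equation in two dimensions}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{Miz} T.~Mizumachi, \emph{Asymptotic stability of small solitary waves to 1D nonlinear Schr\"odinger equations with potential}, J. Math. Kyoto Univ. 48 (2008).

\bibitem{NS} K.~Nakanishi, W.~Schlag, \emph{Global dynamics above the ground state energy for the focusing nonlinear Klein-Gordon equation}, J. Differential Equations 250 (2011).

\bibitem{OT} T.~Ozawa, Y.~Tsutsumi, \emph{Space-time estimates for null gauge forms and nonlinear Schr\"odinger equations}, Differential Integral Equations 11 (1998).

\bibitem{PS} L.~E.~Payne, D.~H.~Sattinger, \emph{Saddle points and instability of nonlinear hyperbolic equations}, Israel J. Math. 22 (1975).

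\bibitem{Sch} T.~Schottdorf, \emph{Global existence without decay for quadratic Klein-Gordon equations}, arXiv:1209.1518.

\bibitem{Sh} J.~Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{W} M.~I.~Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).

\end{thebibliography}

\end{document}
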